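\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{question}{Question}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\Sel}{\operatorname{Sel}}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1.}}

\begin{document}
\title{Realizing Algebraic Invariants of Hyperbolic Surfaces with Integral Traces}
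\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K\subset\R$ be a number field and $A$ a quaternion algebra over $K$ that splits over $\R$. Suppose $A$ splits at one more archimedean place. We prove that, in every genus $g\geq2$, the closed hyperbolic surfaces with invariant trace field $K$, invariant quaternion algebra $A$ and algebraic integer traces are dense in Teichm\"uller space. The remaining pairs $(K,A)$ are arithmetic, and only finitely many of them occur with integral traces in a given genus. This answers a question of Jeon. The same dichotomy holds for traces that are integral outside a prescribed finite set of primes.
\end{abstract}
\maketitle

\section{Introduction}
Neumann \cite{Ne} asked which number fields and quaternion algebras occur as the invariants of hyperbolic manifolds. Let $S_g$ be the closed orientable surface of genus $g\geq 2$. By a \emph{pair} $(K,A)$ we mean a number field $K\subset\R$ together with a quaternion algebra $A$ over $K$ that splits at the place $v_0$ given by the inclusion. Jeon settled the problem for surfaces.

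\begin{theorem}[\cite{Je}]\label{jeon}
For every $g\geq2$, every pair $(K,A)$ consists of the invariant trace field and the invariant quaternion algebra of some hyperbolic structure on $S_g$.
\end{theorem}

His construction gives no control on the denominators of the traces, and he posed the following problem \cite[Question 2]{Je}.

\begin{question}\label{qe}
Given $g$ and $(K,A)$, can the structure be chosen so that all of its traces are algebraic integers?
\end{question}

Kahn and Markovic \cite{KM} had announced a construction with integral traces for nonsplit $A$, in a genus that depends on the pair (see the account in \cite{Je}). Jeon conjectured that only finitely many pairs occur in each genus. Cosac and D\'oria \cite{CD} disproved this by finding infinitely many totally real trace fields in each genus. More recently, Baldi and Lam \cite{BL} showed that the Teichm\"uller component of the four-punctured sphere contains infinitely many mapping class group orbits of points over any real ring of $T$-integers other than $\Z$. These results do not prescribe the quaternion algebra in a fixed genus.

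Call a pair \emph{arithmetic} if $A$ ramifies at every archimedean place other than $v_0$. In that case $K$ is totally real and integral traces force the surface to be arithmetic. We show that this is the only obstruction.

\begin{theorem}\label{main}
Let $g\geq2$. If the pair $(K,A)$ is not arithmetic, then the hyperbolic structures on $S_g$ with integral traces and invariants $(K,A)$ are dense in the Teichm\"uller space of $S_g$. Only finitely many arithmetic pairs are the invariants of a structure on $S_g$ with integral traces.
\end{theorem}

Thus every nonarithmetic pair occurs already in genus two. This includes $(K,M_2(K))$ for all $K\neq\Q$, and fields that are not totally real.

We prove a more general statement. For a finite set $T$ of finite places of $K$, let $\OO_T$ be the ring of $T$-integers, and call a number \emph{$T$-integral} if it is integral over $\OO_T$. We write $\infty$ for the set of archimedean places.

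\begin{theorem}\label{general}
Let $g\geq2$, let $(K,A)$ be a pair and let $T$ be a finite set of finite places of $K$. Consider the hyperbolic structures on $S_g$ with invariants $(K,A)$ and $T$-integral traces.
\begin{enumerate}
\item[(a)] If $A$ splits at some place of $\infty\cup T$ other than $v_0$, they are dense in Teichm\"uller space.
\item[(b)] Otherwise they are arithmetic. For fixed $g$, such structures fall into finitely many isometry classes, even when $K$, $A$ and $T$ vary.
\end{enumerate}
\end{theorem}

Theorem \ref{main} is the case $T=\emptyset$. Taking for $T$ a single prime at which $A$ splits, we see that in Theorem \ref{jeon} the denominators can always be confined to that prime.

The proof has two parts. In Section \ref{one} we construct one surface of genus two, and in Section \ref{two} we deduce density by twisting. The sieve theorem used in the construction is proved in Section \ref{sieve}.

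As in \cite{Je}, the surface is made of two copies of a one-holed torus. To keep the traces integral we glue them by a unit of the quadratic field generated by the boundary element. Bending by units is a familiar way to deform surface groups inside lattices (see for instance \cite{Au}). Luo and Yu \cite{LY} apply it to a doubled one-holed torus in lattices of $\mathrm{PSL}_n(\R)$, using the identity component of the centralizer, and their groups are not Hitchin. For a Fuchsian group, the gluing must exchange the two sides of the boundary. We therefore need a solution of an equation of negative Pell type, in a field that varies with the torus, while the algebra stays equal to $A$.

We obtain it from genus theory and the Maynard--Tao sieve \cite{Ma,CHLPT}. Several devices are borrowed: configurations of integers with divisible differences from Heath-Brown \cite{HB}, repeated use of Maynard's theorem from Tao and Ziegler \cite{TZ}, and the reduction of a Selmer group one prime at a time from Mazur and Rubin \cite{MRu}. A sieve cannot prescribe the number of prime factors of the discriminant. We get around this by preparing many discriminants at once, so that one of them works whatever those numbers turn out to be.

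\section{Preliminaries}\label{pre}

Fix $(K,A)$ and $T$. Let $\OO$ be the ring of integers of $K$, and regard $A$ as a subring of $M_2(\R)$ through $v_0$. Inequalities between elements of $K$ refer to $v_0$ unless another place is named.

\subsection{Trace Field and Quaternion Algebra}
The invariant trace field of a cocompact Fuchsian group $\Gamma$ is generated by the numbers $\tr^2\gamma$, $\gamma\in\Gamma$. The invariant quaternion algebra is generated over this field by the squares of the lifts to $\mathrm{SL}_2(\R)$. Both are commensurability invariants \cite{MR}. If $\Gamma\subset A^\times/K^\times$, then the squares of the lifts lie in $A$. So the invariant trace field is contained in $K$, and if it equals $K$, the invariant algebra is $A$.

\subsection{Creating a Surface}
\begin{lemma}\label{surface}
Let $p,q\in\OO$ be positive, and put $U=pq$ and $D=U(U-1)$. Assume that $U>1$, that $D$ is not a square, and that
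\[
A\cong\Big(\frac{p(p+1),\,q(q+1)}{K}\Big).
\]
Suppose $t\in K(\sqrt D)$ has negative norm, and that $\varepsilon=t/\bar t$ and $(\varepsilon-1)^2(p+1)/(U-1)$ are $T$-integral. Then $A^\times/K^\times$ contains the Fuchsian group of a closed surface of genus two with $T$-integral traces, on which some simple closed geodesic has trace $\pm(4U-2)$.
\end{lemma}
\begin{proof}
Let $\mathbf i,\mathbf j\in A$ anticommute, with $\mathbf i^2=p(p+1)$ and $\mathbf j^2=q(q+1)$. The matrices
\[
\rho=\frac{p+1+\mathbf i}{\sqrt{p+1}},\qquad \sigma=\frac{q+1+\mathbf j}{\sqrt{q+1}}
\]
have determinant one. The traces of $\rho$, $\sigma$ and $\rho^{\pm1}\sigma$ are $2\sqrt{p+1}$, $2\sqrt{q+1}$ and $2\sqrt{(p+1)(q+1)}$. Hence $\gamma=\rho\sigma\rho^{-1}\sigma^{-1}\in A$ has trace $2-4U<-2$, and $H=\langle\rho,\sigma\rangle$ is the group of a one-holed torus with boundary $\gamma$ (see \cite{Go}).

Identify $K(\sqrt D)$ with $K(\gamma)$. Then $t$ commutes with $\gamma$ and has negative determinant, so it exchanges the two sides of the axis of $\gamma$. The tori of $H$ and $tHt^{-1}$ therefore glue along their boundary, and $\langle H,tHt^{-1}\rangle$ is the Fuchsian group of a closed surface of genus two.

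Write $\tau=t/\sqrt{\Nm t}=a+b\gamma$ with $a,b$ algebraic. Then
\[
\tr\tau=2(a+b)-4Ub,\qquad \tr^2\tau-4=16b^2D=(\varepsilon-1)^2/\varepsilon .
\]
Since $\varepsilon$ is a unit outside $T$, $\tr\tau$ is $T$-integral. From $\tr(\rho^{-1}\gamma)=\tr\rho$ and $\tr(\gamma\sigma)=\tr\sigma$ we get
\[
\tr(\rho^{-1}\tau)=\sqrt{p+1}\,(\tr\tau+4Ub),\qquad \tr(\tau\sigma)=\sqrt{q+1}\,(\tr\tau+4Ub).
\]
These are $T$-integral, because $(4Ub)^2=(\varepsilon-1)^2U/(\varepsilon(U-1))$ and $q+1=(p+1)q-(U-1)$. By the Fricke relations \cite{Go}, every trace in a three-generator group is integral over the ring generated by the traces of the generators and of their pairwise products. Apply this to $\rho^{-1},\sigma,\tau$.
\end{proof}

\subsection{Norms of Units}
Let $V_v=K_v^\times/K_v^{\times2}$, equipped with the Hilbert symbol $(\,,)_v$. We write $a\sim b$ for equality of square classes. For $D\in K_v^\times$, let $W_v$ be the group of invertible $t\in K_v[X]/(X^2-D)$ such that $t/\bar t$ is a unit, this condition being omitted when $v\in\infty\cup T$. Let $\LL_v=\LL_v(D)\subset V_v$ be the group of norms from $W_v$, and let $\LL_v^\perp$ be its annihilator. There are three cases.
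\begin{itemize}
\item If $D\not\sim1$, then $\LL_v^\perp=\{1,D\}$.
\item If $D\sim1$ and $v\in\infty\cup T$, then $\LL_v^\perp=\{1\}$.
\item If $D\sim1$ and $v\notin\infty\cup T$, then $\LL_v$ consists of the classes of even valuation, and $\LL_v^\perp$ has order two.
\end{itemize}
In particular, if $v\notin T$ is an odd prime and $v(D)$ is even, both $\LL_v$ and $\LL_v^\perp$ consist of the classes of units.

\begin{lemma}\label{units}
Let $D\in K^\times$ be a nonsquare and $F=K(\sqrt D)$. Suppose that $1$ and $D$ are the only square classes of $K$ lying in $\LL_v^\perp$ for all $v$. If $\eta\in K^\times$ lies in $\LL_v$ for all $v$, then $\eta=\Nm t$ for some $t\in F$ such that $t/\bar t$ is a unit outside $T$.
\end{lemma}
\begin{proof}
Let $W$ be the group of ideles of $F$ in $\prod W_v$. It contains $\mathbb A_K^\times$, and $G=\mathbb A_F^\times/F^\times W$ is a quotient of the class group of $F$.

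Let $\chi$ be a character of $G$ with $\chi^2=1$. It is trivial on $\mathbb A_K^\times$, hence Galois invariant. Its class field is then Galois over $K$ of degree at most four, hence abelian. So $\chi=\psi\circ\Nm$ for an idele class character $\psi$ of $K$, and $\psi^2=\chi|_{\mathbb A_K^\times}=1$. Thus $\psi=\prod_v(\mu,\cdot)_v$ with $\mu\in K^\times$. Since $\chi$ kills $W$, we have $\mu\in\LL_v^\perp$ for all $v$. Hence $\mu\sim1$ or $\mu\sim D$, and $\chi=1$. Therefore $|G|$ is odd.

We have $\eta=\Nm w$ for some $w\in W$, and $\eta=\Nm t_0$ for some $t_0\in F$ by Hasse's theorem. By Hilbert 90, $t_0/w=s/\bar s=s^2/\Nm s$ for an idele $s$. So $s^2$, and hence $s$, is trivial in $G$. Write $s=fw'$ with $f\in F^\times$ and $w'\in W$. Then $t=t_0\bar f/f$ lies in $W$ and has norm $\eta$.
\end{proof}

\subsection{Primes}
We freely use Hilbert reciprocity, strong approximation, Chebotarev's theorem, and the existence of prime elements with prescribed signs in any reduced residue class. A \emph{residue} modulo an odd prime is a nonzero square, and a \emph{nonresidue} is a nonsquare. We also need two standard facts.
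\begin{enumerate}
\item[(F1)] Let $S$ be a finite set of places containing $\infty$ and the primes over $2$, such that the ring $\OO_S$ of $S$-integers is principal. Then $\OO_S^\times/\OO_S^{\times2}$ embeds in $\bigoplus_{v\in S}V_v$ as a subspace of dimension $|S|$ which is its own annihilator.
\item[(F2)] Given $j$ distinct elements $b$ of a finite field of odd order, large in terms of $j$, we can choose $u$ so that the elements $u-b$ have prescribed quadratic characters. This follows from Weil's bound.
\end{enumerate}

Let $\Sigma\supset\infty$ be a finite set of places. For $\alpha\in\OO\setminus\{0\}$, let $[\alpha]$ be the part of $\alpha\OO$ prime to $\Sigma$, and let $\omega([\alpha])$ be its number of prime factors. \emph{Local conditions} on $u\in\OO$ consist of a sign at $v_0$, a nonempty open interval at each other real place, and a nonempty open subset of $\OO_v$ at each finite $v\in\Sigma$.

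\begin{theorem}\label{sv}
There is an integer $C=C(K)\geq1$ with the following property. Let $m\geq1$, $k\geq2$ and $L\geq e^{Cm}$, and let $x_1,\dots,x_L,y_1,\dots,y_k,z\in\OO$ be distinct. Suppose $\Sigma$ contains all primes of norm at most $L+k+1$, and fix local conditions. Assume there are $\Sigma$-units $c_l\in\OO$ such that
\[
P_l=(u-x_l)/c_l
\]
is totally positive and prime to $\Sigma$ whenever $u$ satisfies the local conditions and is large at $v_0$.

For each $b\in\{y_1,\dots,y_k,z\}$, let $a_{b,1},\dots,a_{b,M_b}\in K^\times$ be independent modulo squares. Let $\varphi_b(\fe)\in\{\pm1\}^{M_b}$ be the vector of quadratic residue symbols $(a_{b,s}/\fe)$, and let $E_b\subset\{\pm1\}^{M_b}$ have density at most $1/(Ck^5)$.

Then there are $u\in\OO$ satisfying the local conditions, whose value at $v_0$ is arbitrarily large both absolutely and relative to their other conjugates, such that:
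\begin{enumerate}
\item[(i)] at least $m$ of the $P_l$ are prime elements;
\item[(ii)] the ideals $[u-x_l]$, $[u-y_i]$, $[u-z]$ are nontrivial, pairwise coprime, and prime to any finite set of primes given in advance;
\item[(iii)] $[u-z]$ and all $[u-y_i]$ are squarefree, $\omega([u-z])\leq C$, and $\sum_i\omega([u-y_i])\leq Ck\log k$;
\item[(iv)] for each $b\in\{y_1,\dots,y_k,z\}$, no divisor $\fe$ of $[u-b]$ other than $\OO$ and $[u-b]$ has $\varphi_b(\fe)\in E_b$.
\end{enumerate}
\end{theorem}

The proof is independent of the rest of the paper and is given in Section \ref{sieve}. When only (i) and (ii) are needed, we take $k=2$, arbitrary $y_1,y_2,z$, and empty sets $E_b$.

\section{Proof of Theorem \ref{general} (Part I)}\label{one}

In this section and the next, $A$ splits at two or more places of $\infty\cup T$.

\begin{theorem}\label{seed}
There are $p,q,t$ satisfying the hypotheses of Lemma \ref{surface} such that $\Q(U)=K$ and $D$ is a square at two or more places of $\infty\cup T$.
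\end{theorem}

We look for $p$ and $q$ in the form
\begin{equation}\label{pq}
p=\frac{x-z}{y-x},\qquad q=\frac{u-x}{x-z},\qquad\text{so that}\qquad U=\frac{u-x}{y-x},\qquad U-1=\frac{u-y}{y-x}.
\end{equation}
Then
\begin{equation}\label{classes}
p(p+1)\sim(x-z)(y-z),\qquad q(q+1)\sim(u-x)(u-z),\qquad D\sim(u-x)(u-y).
\end{equation}

The proof runs as follows. \textbf{Step 1} fixes some constants and a combinatorial design. \textbf{Step 2} fixes local models for $p$ and $q$ at a finite set of places. In \textbf{Step 3} we construct $z$ and many candidates $x_l$, $y_i$ for $x$, $y$. In \textbf{Step 4} the sieve produces $u$, and we select $l$ and $i$ according to the prime factors that appear. \textbf{Step 5} identifies the algebra, and \textbf{Step 6} finds $t$.

\step{1} Let $C$ be as in Theorem \ref{sv} and put $\delta=2^{-C-1}$. For a large integer $m$, put
\[
k=m^2,\quad L=\lceil e^{Cm}\rceil,\quad m'=\lceil2^{-C}m\rceil,\quad r_1=\lceil C\delta^{-1}\log k\rceil,\quad M=\lceil(\log k)^4\rceil .
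\]
By Hoeffding's inequality, the sets
\begin{equation}\label{bad}
\Big\{\epsilon\in\{\pm1\}^k:\Big|\sum\epsilon_i\Big|>2\delta k\Big\},\qquad
\Big\{\epsilon\in\{\pm1\}^M:\Big|\sum\epsilon_s\Big|>\frac M{8r_1}\Big\}
\end{equation}
have density at most $1/(Ck^5)$ for large $m$. Call a sequence $\mathbf v_1,\dots,\mathbf v_M$ in $\F_2^j$ \emph{balanced} if $|\sum_s(-1)^{\mathbf v_s\cdot\mathbf f}|\leq M/(8r_1)$ for every nonzero $\mathbf f\in\F_2^j$.

\begin{lemma}\label{design}
For large $m$ there are sets $J(l,i)\subset\{1,\dots,M\}$, for $l\leq L$ and $i\leq k$, with the following property. For every $\Lambda\subset\{1,\dots,L\}$ of size $m'$, fewer than $\delta k$ indices $i$ violate the condition
\begin{quote}
$(*)$ for every $j<r_1$ and every balanced sequence in $\F_2^j$, there is $l\in\Lambda$ such that $(\mathbf v_s)_{s\in J(l,i)}$ is a basis of $\F_2^j$.
\end{quote}
\end{lemma}
\begin{proof}
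Choose the sets independently, as follows: draw $j$ uniformly from $\{0,\dots,r_1-1\}$, and then draw $j$ independent uniform elements of $\{1,\dots,M\}$. By orthogonality, the proportion of terms of a balanced sequence in a subspace of codimension $c$ is at most $2^{-c}+1/(8r_1)$. So a given set indexes a basis with probability at least
\[
\frac1{r_1}\Big(\prod_{c\geq1}(1-2^{-c})-\frac18\Big)\geq\frac1{8r_1}.
\]
For fixed $\Lambda$ and $i$, condition $(*)$ therefore fails with probability at most $r_12^{Mr_1}e^{-m'/(8r_1)}\leq e^{-m'/(16r_1)}$. These events are independent for different $i$. The conclusion of the lemma thus fails with probability at most $L^{m'}2^k\exp(-\delta km'/(16r_1))$, which tends to zero.
\end{proof}

Fix such an $m$ and such sets. Put $L_{k+1}=L$ and $L_{i-1}=\lceil e^{CL_i}\rceil$ for $i=k+1,\dots,1$. Choose $B>L_0+k+3$ so that (F2) applies to $L_0+k+3$ elements in all fields of odd order greater than $B$.

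\step{2} A \emph{model} at $v$ is a choice of $p_v,q_v\in K_v\setminus\{0,-1\}$ with $p_vq_v\neq 1$ and
\[
A\otimes K_v\cong\Big(\frac{p_v(p_v+1),\,q_v(q_v+1)}{K_v}\Big).
\]
Put $U_v=p_vq_v$ and $D_v=U_v(U_v-1)$. For finite $v$ we require that $p_v,q_v\in\OO_v$ and that $U_v-1$ divide $p_v+1$. For archimedean $v$ we take $p_v=q_v=2$ if $A$ splits and $p_v=q_v=-\frac12$ otherwise. In this step $\LL_v$ means $\LL_v(D_v)$.

Let $S_1$ be a finite set of places containing $\infty$, $T$, the ramified places of $A$, the primes over $6$ and the primes of norm at most $B$, such that $\OO_{S_1}$ is principal.

\begin{lemma}\label{models}
There are a finite set $S\supset S_1$, models at all $v\in S$, and $S$-units $p_0,U_0,\eta\in\OO$ such that:
\begin{enumerate}
\item[(a)] $p_v\sim p_0$ for $v\in S$, $U_0$ is totally positive, and $v(p_0)=v(p_v)$ and $v(U_0)=v(U_v)$ for finite $v\in S$;
\item[(b)] $D_v\sim1$ at every $v\in\infty\cup T$ at which $A$ splits;
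\item[(c)] $\eta<0$, $\eta\in\LL_v$ for all $v\in S$, and $\prod_{v\in S}(\eta,1-U_v)_v=1$;
\item[(d)] if $\mu$ is an $S$-unit, $e\in\{0,1\}$ and $\mu U_v^e\in\LL_v^\perp$ for all $v\in S$, then $e=0$ and $\mu$ is a square.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose distinct primes $w_1,w_2,w_3\notin S_1$ with generators $\xi_1,\xi_2,\xi_3$ that are negative at $v_0$ and squares at the other places of $S_1$, and such that $\xi_2,\xi_3$ are nonresidues modulo $w_1$. Put $\eta=\xi_1$ and $\eta_2=\xi_2\xi_3$. By reciprocity, $-1$ is a nonresidue modulo each $w_j$, and $\eta$ is a residue modulo $w_2$ and $w_3$. Also $\eta_2$ is a residue modulo $w_1$.

Choose $p_0\equiv-1\pmod{w_1w_2w_3}$ with the signs of the $p_v$ at the real places, and such that at each finite place of $S_1$ it has odd valuation and $p_0+1$ is a square. To begin with, let $S$ consist of $S_1$, the $w_j$ and the primes dividing $p_0$. We use three kinds of model at finite places.
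\begin{enumerate}
\item[(I)] If $v\mid p_0$, take $p_v=p_0$, and take $q_v$ so small that $q_v+1$ and $1-U_v$ are squares. Choose $q_v\sim-p_0$ if $A$ splits at $v$, so that $D_v\sim1$. Otherwise choose $q_v$ with $(p_0,q_v)_v=-1$.
\item[(II)] At $w_1$ take $p_v=\eta-1$ and $q_v=-1-\eta^2$. Then $q_v(q_v+1)\sim1$, $U_v\sim1$ and $1-U_v\equiv\eta\pmod{\eta^2}$, so $D_v\sim-\eta$. At $w_2$ do the same with $\eta_2$ in place of $\eta$.
\item[(III)] At any other prime $v$, use (F2) to choose a unit $p_v$ with $p_v\sim p_v+1\sim p_0$, and let $q_v$ be a uniformizer. Then $1-U_v\sim1$, and $D_v\sim-p_vq_v$ can be either class of odd valuation. At $w_3$ we arrange $D_v\sim-\eta_2$.
\end{enumerate}
Then (b) holds, and $\eta,\eta_2\in\LL_v$ for all $v\in S$. The symbol $(\eta,1-U_v)_v$ is $-1$ exactly at $v_0$ and $w_1$, which gives (c). The symbol $(\eta_2,1-U_v)_v$ is $-1$ exactly at $w_2$. Since $U_v(1-U_v)=-D_v$, $(\eta_2,D_v)_v=1$ and $\prod_{v\in S}(\eta_2,-1)_v=1$, we get
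\begin{equation}\label{eta2}
\prod_{v\in S}(\eta_2,U_v)_v=-1 .
\end{equation}
All of this persists when we add to $S$ primes of type (III) modulo which $\eta$ and $\eta_2$ are residues.

Let $\Sel$ and $\Sel^*$ be the groups of square classes of $S$-units lying in $\prod_{v\in S}\LL_v$ and in $\prod_{v\in S}\LL_v^\perp$. By (b), the latter product has dimension at most $|S|-2$. So (F1) gives
\[
\dim\Sel\geq\dim\Sel^*+2 .
\]
The classes $\eta$ and $\eta\eta_2$ are not in $\Sel^*$ because they are negative, and $\eta_2$ is not in $\Sel^*$ because of the condition at $w_2$.

Suppose $1\neq\mu\in\Sel^*$. Then there is $\mu'\in\Sel$ outside $\langle\eta,\eta_2\rangle$. Add a prime $v$ of type (III) modulo which $\eta,\eta_2$ are residues and $\mu,\mu'$ are nonresidues. Reciprocity with $\mu'$ shows that every element of the new group $\Sel^*$ has even valuation at $v$. So the new group is contained in the old one, and it omits $\mu$. After finitely many steps $\Sel^*$ is trivial.

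Every nontrivial subextension of $K(\sqrt\eta,\sqrt{\eta_2})$ ramifies at a finite place. So every narrow ideal class contains primes modulo which $\eta$ and $\eta_2$ are residues. Add one last such prime $w$, of type (III), so that $\prod v^{v(U_v)}$, taken over the finite places of $S$, has a totally positive generator $U_0$. Before the condition at $w$ is imposed, the new group $\Sel^*$ has at most one nontrivial element, and that element has odd valuation at $w$. We choose $D_w$ in a different class, so $\Sel^*$ remains trivial. Now (a) holds.

In (d), pairing $\mu U_v^e$ with $\eta_2$ and using \eqref{eta2} gives $e=0$. Then $\mu\in\Sel^*$, so $\mu$ is a square.
\end{proof}

\step{3} From now on, every element called $x,y,z$ or $u$ is taken close to $0,1,-p_v$ or $U_v$ respectively, at each real or finite $v\in S\setminus\{v_0\}$. At $v_0$ we take $z<x<y<u$. We make the approximations close enough that, at every $v\in S$, the six differences of $x,y,z,u$ have the same square classes and valuations as in the model.

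Call a prime element of $\OO$ \emph{good} if it is prime to $S$ and is a square at every place of $S$. If $\varpi$ is good, reciprocity gives the following.
\begin{itemize}
\item Every $S$-unit, and in particular $-1$, is a residue modulo $\varpi$.
\item If $\lambda$ generates $\fl\OO_S$ for a prime $\fl\notin S$ not dividing $\varpi$, then $(\lambda/\varpi)=(\varpi/\fl)$. In particular the residue symbol is symmetric on good primes.
\end{itemize}

\emph{The points $x_l$.} For each subset $\Lambda\subset\{1,\dots,L_0\}$ choose $kM$ good primes, said to be of \emph{type} $\Lambda$. Choose one more good prime $\varpi_*$, of type $\{1,\dots,L_0\}$. We call all these the \emph{test primes}, and take them to be distinct and residues modulo each other. Choose distinct $x_1,\dots,x_{L_0}\in\OO$ such that, for each test prime $\varpi$ of type $\Lambda$,
\[
x_l\equiv0\pmod{\varpi^2}\quad(l\in\Lambda),\qquad x_l\equiv-3\pmod\varpi\quad(l\notin\Lambda).
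\]

\emph{The points $y_i$.} We choose $y_1,\dots,y_k$ in turn, discarding some indices $l$ each time. After $y_i$ has been chosen, $L_i$ indices remain and $d_{li}=y_i-x_l$ is prime for each of them.

Require $y_i\equiv1$ modulo every test prime. Consider the other primes outside $S$ that divide some $x_l-x_{l'}$ or some earlier $d_{l'i'}$. Modulo each of them, require $y_i-x_l$ to be a residue for all remaining $l$, as (F2) allows. Theorem \ref{sv} with $c_l=1$ gives $y_i$ such that $L_i$ of the $y_i-x_l$ are new prime elements, and we keep those indices.

The $d_{li}$ are good, and they are residues modulo the test primes and modulo the earlier $d_{l'i'}$. Moreover $d_{l'i}\equiv x_l-x_{l'}\pmod{d_{li}}$, and $d_{li}$ is a residue modulo every prime factor of $x_l-x_{l'}$ outside $S$. So all the $d_{li}$ are residues modulo each other.

\emph{The point $z$.} Choose new primes $\ff_1,\dots,\ff_k\notin S$ dividing no difference of the points chosen so far. Impose the following conditions.
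\begin{itemize}
\item $z$, $z-1$ and $z+3$ are residues modulo each test prime other than $\varpi_*$, while $z$ and $z-1$ are nonresidues modulo $\varpi_*$.
\item $z\equiv x_l+\alpha d_{li}\pmod{d_{li}^2}$ for all remaining $l$ and all $i$, where $\alpha$ and $\alpha-1$ are nonresidues modulo $d_{li}$.
\item $\ff_i$ divides $y_i-z$ exactly once.
\end{itemize}
Theorem \ref{sv} with $c_l=-p_0\prod_id_{li}$ gives $z$ and $L$ indices $l$ with
\begin{equation}\label{pi}
x_l-z=p_0\,\pi_l\prod_{i}d_{li},
\end{equation}
where the $\pi_l$ are new good primes that divide no other difference of the points. By \eqref{pi}, $\pi_l$ is a nonresidue modulo $\varpi_*$ and modulo each $d_{li}$, and a residue modulo the other test primes.

Discard the other indices and renumber these as $1,\dots,L$. For $i\leq k$ and $s\leq M$, select distinct test primes $\varpi_{is}\neq\varpi_*$ such that
\[
\varpi_{is}\mid x_l\iff s\in J(l,i).
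\]
This is possible because every type occurs $kM$ times. Forget all test primes other than $\varpi_*$ and the $\varpi_{is}$.

Finally, for each $\varpi_{is}$ and each $i'\neq i$, choose a new good prime, the \emph{$i'$-blocker} of $\varpi_{is}$. We require it to divide no difference of the points, to be a nonresidue modulo $\varpi_{is}$, and to be a residue modulo all other test primes, all $d_{lj}$, all $\pi_l$ and all other blockers.

\step{4} Let $\Sigma$ consist of $S$, the test primes, the $d_{li}$, the $\pi_l$, the blockers, and all primes dividing some $y_i-z$. Put
\[
\chi_0=\prod_{v\in S}\big(p_v(p_v+1),\,p_v(q_v+1)\big)_v .
\]
In addition to the conditions at $S$, we impose the following on $u$. Here $\alpha$ denotes a nonresidue modulo the prime in question.
\begin{enumerate}
\item[(U1)] $u\equiv\varpi\pmod{\varpi^2}$ for each test prime $\varpi$.
\item[(U2)] $u\equiv z+d_{li}^2\pmod{d_{li}^3}$ and $u\equiv z+\alpha\pi_l^2\pmod{\pi_l^3}$.
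\item[(U3)] $u\equiv y_i+\alpha\beta\pmod{\beta^2}$ for each $i$-blocker $\beta$.
\item[(U4)] At every other prime of $\Sigma\setminus S$, all of $u-x_l$, $u-y_i$, $u-z$ are units, and $u-z$ and all the $u-x_l$ have the same quadratic character. This character is $-\chi_0$ at the primes $\ff_i$ and $+1$ at the others.
\end{enumerate}
Condition (U4) can be met by (F2). Apply Theorem \ref{sv} with
\[
c_l=U_0\,\varpi_*\,\pi_l\prod_i\Big(d_{li}\prod_{s\in J(l,i)}\varpi_{is}\Big),\qquad a_{z,i}=y_i-z,\qquad a_{y_i,s}=\varpi_{is},
\]
and with the sets \eqref{bad} as $E_z$ and $E_{y_i}$. The $y_i-z$ are independent modulo squares because of the primes $\ff_i$.

Let $\fm_1,\dots,\fm_{r'}$ be the prime factors of $[u-z]$, so that $1\leq r'\leq C$. Among the indices $l$ with $P_l$ prime, there is a set $\Lambda$ of size $m'$ on which the vector $\big((x_l-z)/\fm_j\big)_{j<r'}$ of residue symbols is constant. Expand in characters and apply (iv) to the divisors of $\fm_1\cdots\fm_{r'-1}$. This shows that $\big((y_i-z)/\fm_j\big)_{j<r'}$ equals the same vector for at least
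\[
2^{1-r'}k-2\delta k\geq2\delta k
\]
indices $i$. By (iii), fewer than $\delta k$ indices have $\omega([u-y_i])>r_1$. Fewer than $\delta k$ violate $(*)$ for $\Lambda$. Fix one of the indices $i$ that remain.

Let $\fl_1,\dots,\fl_r$ be the prime factors of $[u-y_i]$, so that $1\leq r\leq r_1$. Let $\mathbf v_s\in\F_2^{r-1}$ be the vector of symbols $(\varpi_{is}/\fl_j)_{j<r}$, written additively. By (iv) this sequence is balanced. So we can fix $l\in\Lambda$ such that
\begin{equation}\label{basis}
(\mathbf v_s)_{s\in J(l,i)}\ \text{ is a basis of }\F_2^{r-1}.
\end{equation}

Put $x=x_l$ and $y=y_i$, and define $p,q$ by \eqref{pq}. They are integral at $S$ by the choice of models, and elsewhere by \eqref{pi} and (U2). They are positive and $U>1$. If $u$ is large enough, $U$ exceeds all its other conjugates in absolute value, so $\Q(U)=K$. By Lemma \ref{models}(b), $D$ is a square at two or more places of $\infty\cup T$.

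\step{5} Put $a=(x-z)(y-z)$ and $b=(u-x)(u-z)$. By \eqref{classes}, we must show that $(a,b)_v$ is the local invariant of $A$ at every place. This holds on $S$ by the choice of models. It is trivial at the other primes of $\Sigma$, as the following list shows.
\begin{itemize}
\item At a test prime, $a\sim1$.
\item At $d_{l'i'}$ we have $u-z\sim1$. If $l'\neq l$, then $u-x\equiv d_{li'}$, so $b\sim1$. If $l'=l$ and $i'\neq i$, then $y-z\equiv d_{li}$, so $a\sim b\sim x-z$ and $(a,b)_v=(a,-1)_v=1$. If $(l',i')=(l,i)$, then $a\sim\alpha(\alpha-1)\sim1$.
\item At $\pi_l$, both $y-z\equiv d_{li}$ and $u-z$ are in the class of a nonresidue. So $a\sim b$, and again $(a,b)_v=(a,-1)_v=1$.
\item At the other $\pi_{l'}$ and at the blockers, $a$ and $b$ have even valuation.
\item At the primes in (U4), $b\sim1$.
\end{itemize}
Hence $\prod_{v\in\Sigma}(a,b)_v=1$.

The same list evaluates $(a,u-z)_v$. Its product over $S$ is $\chi_0$. It equals $-1$ at $\pi_l$, equals $-\chi_0$ at $\ff_i$, and is trivial at the other primes of $\Sigma$. So $\prod_{v\in\Sigma}(a,u-z)_v=1$, and therefore $\prod_{v\in\Sigma}(a,u-x)_v=1$.

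Outside $\Sigma$, $a$ is a unit, and $b$ is a unit except at $P_l$ and the $\fm_j$. Reciprocity for $(a,u-x)$ shows that $a$ is a residue modulo $P_l$. It is a residue modulo $\fm_j$ for $j<r'$ by the choice of $l$ and $i$, and then modulo $\fm_{r'}$ by reciprocity. Thus $A\cong\big(\frac{a,\,b}K\big)$.

\step{6} The prime factors of $U$ outside $S$ are $P_l$ and
\begin{equation}\label{list1}
\varpi_*,\qquad\pi_l,\qquad d_{li'}\ \ (i'\neq i),\qquad\varpi_{i's}\ \ (i'\leq k,\ s\in J(l,i')).
\end{equation}
The prime factors of $U-1$ outside $S$ are $\fl_1,\dots,\fl_r$ and
\begin{equation}\label{list2}
d_{l'i}\ \ (l'\neq l),\qquad\text{the $i$-blockers}.
\end{equation}
Each occurs to the first power. In particular $D$ is not a square.

Let $\PP$ be the set of primes in \eqref{list1} and \eqref{list2}. Call the primes $\varpi_{is}$ with $s\in J(l,i)$ \emph{active}. Two members of $\PP$ are residues modulo each other, with the following possible exceptions: $\varpi_*$ and $\pi_l$; a test prime and its $i$-blocker; $\pi_l$ and a prime $d_{l'i'}$. In the first two cases they are nonresidues. An active prime has no $i$-blocker, so it is a residue modulo every other member of $\PP$.

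By \eqref{classes} and (U1)--(U3), the local class of $D$ at $\varpi\in\PP$ is
\begin{equation}\label{Dlocal}
D\sim\varpi\ \text{ if $\varpi$ is a test prime},\qquad D\sim\alpha\varpi\ \text{ if $\varpi$ is some $d_{l'i'}$ or a blocker},
\end{equation}
where $\alpha$ is a nonresidue.

We now verify the hypothesis of Lemma \ref{units}. Let $\mu\in K^\times$ lie in $\LL_v^\perp$ for all $v$. It has even valuation at the primes outside $S$ that do not divide $D$. Let $\lambda_j$ generate $\fl_j\OO_S$. After multiplying $\mu$ by $D$ if necessary, we may write
\[
\mu\sim U^e\mu_1\prod_{j<r}\lambda_j^{f_j},\qquad e,f_j\in\{0,1\},
\]
where $\mu_1$ is an $S$-unit times a product of distinct members of $\PP$.

At every prime of $\PP$ we have $U\sim1$ or $U\sim-D\sim D$, so $U\in\LL_v^\perp$. At an active prime $\varpi_{is}$, the group $\LL_v^\perp=\{1,\varpi_{is}\}$ also contains $\mu_1$. Hence $\prod\lambda_j^{f_j}$ is a residue there, which says that $\mathbf v_s\cdot\mathbf f=0$. By \eqref{basis}, $\mathbf f=0$.

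It follows that $\mu_1\in\{1,D\}$ in $V_v$ for every $v\in\PP$. We use these conditions in turn, together with \eqref{Dlocal}.
\begin{itemize}
\item The condition at $\varpi_*$ shows that $\pi_l\nmid\mu_1$.
\item The condition at each $d_{l'i'}\in\PP$ then shows that $d_{l'i'}\nmid\mu_1$.
\item The condition at $\pi_l$ then shows that $\varpi_*\nmid\mu_1$.
\item If $\varpi_{i's}\in\PP$ is not active, the condition at $\varpi_{i's}$ shows that its $i$-blocker does not divide $\mu_1$. The condition at that blocker then shows that $\varpi_{i's}\nmid\mu_1$.
\item The condition at any remaining $i$-blocker shows that it does not divide $\mu_1$.
\end{itemize}
So $\mu_1=\mu_0\prod_{s\in J(l,i)}\varpi_{is}^{e_s}$ with $\mu_0$ an $S$-unit. Good primes are squares on $S$, so Lemma \ref{models}(d) gives $e=0$ and $\mu_0\sim1$. The conditions at $\fl_1,\dots,\fl_{r-1}$ now read $\sum e_s\mathbf v_s=0$, and \eqref{basis} gives $\mu\sim1$. This verifies the hypothesis.

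By \eqref{basis} again, we can multiply $\eta$ by a product of active primes to obtain an element $\eta'<0$ that is a residue modulo $\fl_1,\dots,\fl_{r-1}$. It is also a residue modulo every nonactive prime of $\PP$. Hence $(\eta',1-U)_v=1$ for all $v\notin S$ except possibly $\fl_r$. By Lemma \ref{models}(c) and reciprocity, $\eta'$ is a residue modulo $\fl_r$ as well. At an active prime, $\eta'\sim1$ or $\eta'\sim-D$. So $\eta'\in\LL_v$ for all $v\neq P_l$, and reciprocity for $(\eta',D)$ gives the same at $P_l$.

Lemma \ref{units} yields $t$ of norm $\eta'<0$ such that $\varepsilon=t/\bar t$ is a unit outside $T$. At the finite places of $S$, $U-1$ divides $p+1$. If $v\notin S$ divides $U-1$, then $v(U-1)=v(D)=1$ and $v(\eta')=0$. So $v$ ramifies in $K(\sqrt D)$ and $t$ is a unit at the prime above it. Hence $\varepsilon\equiv1$ modulo that prime, and $U-1$ divides $(\varepsilon-1)^2$ there. Thus $(\varepsilon-1)^2(p+1)/(U-1)$ is $T$-integral, and Theorem \ref{seed} is proved.\qed

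\section{Proof of Theorem \ref{general} (Part II)}\label{two}

Let $\mathcal X$ be the set of points of the Teichm\"uller space of $S_g$ whose holonomy can be conjugated into $A^\times/K^\times$, has invariant trace field $K$, and has $T$-integral traces. To prove (a), it suffices to show that $\mathcal X$ is dense.

For $X\in\mathcal X$ and a simple closed geodesic $\gamma$, let $F_\gamma\subset A$ be the quadratic algebra generated by its holonomy. Let $E_\gamma$ be the group of $T$-integral elements of norm one in $F_\gamma$. Call $\gamma$ \emph{flexible} on $X$ if $E_\gamma$ has rank at least two. If $F_\gamma$ is a field, then by Dirichlet's theorem the rank is the number of places of $\infty\cup T$ that split in $F_\gamma$. Theorem \ref{seed} and Lemma \ref{surface}, followed by a cover of degree $g-1$, therefore give a point $X_0\in\mathcal X$ with a flexible geodesic $\gamma_0$.

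Let $\operatorname{tw}_\gamma^s$ denote the Fenchel--Nielsen twist through distance $s$ along $\gamma$.

\begin{lemma}\label{twist}
Let $\gamma$ be flexible on $X\in\mathcal X$, and let $\gamma'$ be a simple closed geodesic that crosses $\gamma$. For a dense set of $s\in\R$, the point $\operatorname{tw}_\gamma^sX$ lies in $\mathcal X$ and $\gamma'$ is flexible on it.
\end{lemma}
\begin{proof}
Choose a finite extension $K'/K$ such that the determinant one lifts of the holonomy lie in $A\otimes K'$. Let $R$ be the integral closure of $\OO_T$ in $K'$. The lifts have traces in $R$, so they span an $R$-order $\mathcal A$.

Some integer polynomial in the squared traces is an algebraic integer $\theta$ that generates $K$. Choose a rational prime $\ell$, not below $T$, that does not divide $[\OO:\Z[\theta]]$. A subgroup $E$ of finite index in $E_\gamma$ lies in $1+\ell\mathcal A$ and has positive eigenvalues at $v_0$.

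Given $t\in E$, bend the holonomy by $t$: conjugate one side by $t$ if $\gamma$ separates, and multiply the stable letter by $t$ otherwise. The result is the holonomy of $\operatorname{tw}^s_\gamma X$, where $s$ is the signed translation length of $t$. It lies in $A^\times/K^\times$, and its lifts lie in $\mathcal A$ and are congruent to the old ones modulo $\ell\mathcal A$. So the new squared traces lie in $\OO_T$ and are congruent to the old ones modulo $\ell$. The new value of $\theta$ still generates the ring $\OO_T/\ell\OO_T$, so it has degree $[K:\Q]$. Hence $\operatorname{tw}_\gamma^sX\in\mathcal X$. The map $t\mapsto s$ is an injective homomorphism on a group of rank at least two, so its image is dense.

It remains to consider $\gamma'$. Suppose it is not flexible at a point of $\mathcal X$, and write $\tr^2\gamma'=\lambda+\lambda^{-1}+2$ with $\lambda\in E_{\gamma'}$. If $F_{\gamma'}$ is a field, then $v_0$ is the only place of $\infty\cup T$ that splits in it. So $\tr^2\gamma'$ is an algebraic integer of $K$ whose other conjugates have absolute value at most $4$. If $F_{\gamma'}\cong K\times K$, then $\lambda$ lies in $\OO_T^\times$, which has rank at most one and so is discrete in $\R^\times$. In both cases, only finitely many values of $\tr^2\gamma'$ in a bounded interval are possible. The length of $\gamma'$ is a strictly convex function of $s$ \cite{Ke}. So only finitely many $s$ in each bounded interval have to be excluded.
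\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
The twist vector fields of simple closed geodesics span every tangent space of Teichm\"uller space \cite{Wo}. The group generated by their flows thus has open orbits, and is transitive by connectedness. So any point can be written as
\[
\operatorname{tw}_{\gamma_j}^{s_j}\cdots\operatorname{tw}_{\gamma_1}^{s_1}\operatorname{tw}_{\gamma_0}^{s_0}X_0 .
\]
By inserting twists of distance zero, we may assume that consecutive curves cross. Applying Lemma \ref{twist} successively, we can perturb $s_0,\dots,s_j$ by arbitrarily small amounts so that the point lies in $\mathcal X$. This proves (a).

In case (b) the pair is arithmetic and $A$ ramifies at every prime of $T$. Elements of norm one in a local division algebra have integral trace, so all the traces are algebraic integers. By Takeuchi's criterion \cite{Ta}, the group is arithmetic. There are only finitely many conjugacy classes of arithmetic Fuchsian groups of coarea $4\pi(g-1)$ \cite{Bo}.
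\end{proof}

\section{Proof of Theorem \ref{sv}}\label{sieve}

We use the Maynard--Tao weights in the Fourier-analytic form of \cite{Po}. The point requiring care is that $C$ must depend only on $K$.

A \emph{box} $\mathfrak B$ is the set of $\alpha\in\OO$ with $0<\alpha\leq Y_v$ at the real places and $|\alpha|\leq Y_v$ at the complex places. Multiplication by a totally positive unit makes the $Y_v$ comparable. Let $\Pi(\mathfrak B)$ be the number of prime elements in $\mathfrak B$, and let $\Pi(\mathfrak B;\fq,a)$ count those congruent to $a$ modulo $\fq$. Let $\kappa_K$ be the residue of $\zeta_K$ at $1$. The theorems of Mitsui \cite{Mi} and Hinz \cite{Hi} state that $\Pi(\mathfrak B)\sim|\mathfrak B|/(\kappa_K\log|\mathfrak B|)$, and that there is $\vartheta=\vartheta(K)>0$ such that, for every $c>0$,
\begin{equation}\label{BV}
\sum_{\Nm\fq\leq|\mathfrak B|^\vartheta}\ \max_{(a,\fq)=1}\Big|\Pi(\mathfrak B;\fq,a)-\frac{\Pi(\mathfrak B)}{\phi(\fq)}\Big|\ll_c\frac{|\mathfrak B|}{(\log|\mathfrak B|)^c}.
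\end{equation}
Put $n=[K:\Q]$ and $\theta=\frac1{30}\min(\vartheta,1/n)$.

In this section $b$ runs over all the points $x_l,y_i,z$ unless stated otherwise. Let $w$ be large. Add to $\Sigma$ the primes of norm at most $w$, the primes given in (ii), and the primes occurring in $2$, in the $a_{b,s}$ or in the differences of the points. At each new prime, require $u$ to be incongruent to every point. This does not change the ideals $[u-b]$, and it makes them pairwise coprime.

Shrink the local conditions to bounded intervals, whose closures avoid the points, and a single residue class, whose modulus is divisible by exactly the primes of $\Sigma$. We may assume that each $u-b$ has constant valuation and square class at each place of $\Sigma$. By reciprocity, $\varphi_b([u-b])$ is then constant.

Let $\mathcal U$ be the set of such $u$ with $N<|u|\leq2N$ at $v_0$ and $\sqrt N<|u|\leq2\sqrt N$ at each of the $r_2$ complex places. Put $X=N^{1+r_2}$. Then $|\mathcal U|\asymp X$ and $\Nm[u-b]\asymp X$, so (ii) holds for large $N$. After scaling by a unit, the usual lattice point count shows that a residue class modulo an ideal $\fq$ prime to $\Sigma$, with $\Nm\fq\leq X$, contains
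\begin{equation}\label{count}
|\mathcal U|/\Nm\fq+O\big((X/\Nm\fq)^{1-1/n}\big)
\end{equation}
elements of $\mathcal U$.

Fix a smooth real function $f$ on $[0,\infty)$, supported in $[0,1]$, with $f(0)=1$, and put $c_f=\int f'^2$. Let $\Phi_0$ be a smooth real function on $[0,\infty)^L$ supported in $\sum t_l\leq2$, and put
\[
\Phi(t)=\Phi_0(t_{x_1},\dots,t_{x_L})\,f(t_z)\prod_if(t_{y_i}).
\]
Put $R=X^\theta$. Let $R_b=R^{1/k}$ if $b$ is one of the $y_i$, and $R_b=R$ otherwise. Define
\[
\nu_\Phi(u)=\bigg(\sum_{\fd_b\mid[u-b]}\Phi\Big(\Big(\frac{\log\Nm\fd_b}{\log R_b}\Big)_b\Big)\prod_b\mu(\fd_b)\bigg)^2,
\]
where $\mu$ is the M\"obius function. Only terms with $\prod\Nm\fd_b\leq R^4$ occur, and $\nu_\Phi\ll_\epsilon X^\epsilon$.

For a function $\Psi$ on an orthant, let $I(\Psi)$ be the integral of the square of its mixed derivative, taken once in each variable. Let $\zeta_\Sigma$ be $\zeta_K$ without the Euler factors in $\Sigma$, let $\kappa$ be its residue at $1$, and put $H=|\mathcal U|\prod_b(\kappa\log R_b)^{-1}$. We write $o(1)$ for a quantity that tends to zero when first $N\to\infty$ and then $w\to\infty$.

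\begin{lemma}\label{sums}
There is a constant $C_1$, depending only on $K$ and $f$, such that the following hold.
\begin{enumerate}
\item[(a)] $\sum_{u\in\mathcal U}\nu_\Phi(u)=(I(\Phi)+o(1))H$.
\item[(b)] The sum restricted to those $u$ for which $P_l$ is prime is $(\theta I(\Phi|_{t_{x_l}=0})+o(1))H$.
\item[(c)] The sum restricted to those $u$ that violate {\rm(iii)} or {\rm(iv)} is at most $(C_1I(\Phi)/C+o(1))H$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\Phi(t)=\int\exp(-\sum_bt_b(1+i\xi_b))\widehat\Phi(\xi)\,d\xi$, where $\widehat\Phi=\widehat\Phi_0\prod\widehat f$ decreases rapidly. For two copies $\xi,\xi'$ of the variable, put
\[
s_b=\frac{1+i\xi_b}{\log R_b},\qquad s'_b=\frac{1+i\xi'_b}{\log R_b},\qquad 1-\gamma_b(\fp)=(1-\Nm\fp^{-s_b})(1-\Nm\fp^{-s_b'}),
\]
and $\gamma=\sum_b\gamma_b$. Note that $|\gamma_b|\leq3$.

Fix $b_0\in\{y_1,\dots,y_k,z\}$. For squarefree $\fe$ prime to $\Sigma$ with $\Nm\fe\leq X^{2/3}$, let $\mathcal S(\fe)$ be the sum of $\nu_\Phi(u)$ over those $u$ with $\fe\mid[u-b_0]$. Expand the square and use \eqref{count}. A prime outside $\Sigma$ divides at most one of the $u-b$, so the main term of $\mathcal S(\fe)$ is
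\begin{equation}\label{euler}
|\mathcal U|\iint\widehat\Phi(\xi)\widehat\Phi(\xi')\prod_{\fp\notin\Sigma}\Big(1-\frac{\gamma(\fp)}{\Nm\fp}\Big)\prod_{\fp\mid\fe}\frac{1-\gamma_{b_0}(\fp)}{\Nm\fp-\gamma(\fp)}\,d\xi\,d\xi'.
\end{equation}
The errors, summed over all $\fe$, are $O(X^{1-1/(3n)+8\theta+\epsilon})$, which is $o(H)$.

The first product in \eqref{euler} equals
\[
\big(1+O(1/w)\big)\prod_b\frac{\zeta_\Sigma(1+s_b+s_b')}{\zeta_\Sigma(1+s_b)\,\zeta_\Sigma(1+s'_b)},
\]
with an implied constant that depends only on $K$, $L$ and $k$. After multiplication by $\kappa\log R_b$, the factor indexed by $b$ tends to $(1+i\xi_b)(1+i\xi_b')/(2+i\xi_b+i\xi_b')$ as $N\to\infty$. It is also bounded by a polynomial in $|\xi_b|,|\xi_b'|$, uniformly in $N$. The integral of the product of these limits against $\widehat\Phi(\xi)\widehat\Phi(\xi')$ is $I(\Phi)$. Taking $\fe=\OO$ proves (a).

For (b), only the terms with $\fd_{x_l}=\OO$ contribute. Centre the annuli at $x_l$; this affects $O(X^{1-c})$ values of $u$ for some $c>0$, which is negligible. Then $P_l$ ranges over a reduced residue class in a signed combination of boundedly many boxes of size $\asymp X$. In a compatible class modulo $\fq$, the number of primes has main term $\Pi_0/\phi(\fq)$, where $\Pi_0\sim|\mathcal U|/(\kappa\log X)$. The moduli have norm $O(R^8)$ and occur with multiplicities bounded by a divisor function. So the total error is $o(H)$, by \eqref{BV} and the Cauchy--Schwarz inequality. The main term is evaluated as in (a), with one variable fewer and with $\Nm\fp-1$ in the denominators. Since $\log R/\log X=\theta$, this gives (b).

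For (c), put
\[
Z=|1+i\xi_{b_0}|\,|1+i\xi'_{b_0}|\,\frac{\log X}{\log R_{b_0}},\qquad h(\fp)=\min\Big(4,\Big(\frac{Z\log\Nm\fp}{\log X}\Big)^2\Big),
\]
and extend $h$ multiplicatively. Then $|1-\gamma_{b_0}(\fp)|\leq h(\fp)$. Mertens' estimates give
\begin{equation}\label{mertens}
\sum_{\Nm\fp\leq X}\frac{h(\fp)}{\Nm\fp}\leq4\log Z+O_K(1),
\end{equation}
and for fixed $\xi,\xi'$ we have $\sum_\fp h(\fp)/\Nm\fp^2\to0$ as $N\to\infty$.

Let $\mathcal E$ be any set of ideals $\fe$ as above, and sum \eqref{euler} over $\mathcal E$. By the last two facts and dominated convergence, we may replace $\Nm\fp-\gamma(\fp)$ by $\Nm\fp$ at a cost of $o(H)$. The sum over $\mathcal E$ then depends only on $\xi_{b_0}$ and $\xi'_{b_0}$. We integrate out the other variables as in (a), and only afterwards take absolute values. This gives
\begin{equation}\label{key}
\frac1H\sum_{\fe\in\mathcal E}\mathcal S(\fe)\leq\frac{I(\Phi)}{c_f}\iint|\widehat f(\xi_{b_0})\widehat f(\xi'_{b_0})|\,|1+i\xi_{b_0}|\,|1+i\xi'_{b_0}|\sum_{\fe\in\mathcal E}\frac{h(\fe)}{\Nm\fe}\,d\xi_{b_0}\,d\xi_{b_0}'+o(1).
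\end{equation}

First take $\mathcal E$ to consist of primes. At most one prime factor of $[u-b_0]$ has norm greater than $X^{2/3}$. By \eqref{mertens} and \eqref{key}, the sum of $\nu_\Phi(u)\,\omega([u-b_0])$ is at most $(C_2I(\Phi)+o(1))H$ if $b_0=z$, and at most $(C_2I(\Phi)\log k+o(1))H$ otherwise. Here $C_2$ depends only on $K$ and $f$. Markov's inequality now handles the two bounds in (iii).

Next we treat square factors. For $\Nm\fp\leq X^{1/3}$, the condition $\fp^2\mid[u-b_0]$ gives the main term of $\mathcal S(\fp)$ divided by $\Nm\fp$. These terms sum to $o(H)$, and so do the errors. Squares of larger primes divide $[u-b_0]$ for only $O(X^{2/3})$ values of $u$, and these also contribute $o(H)$.

Finally, suppose $[u-b_0]$ is squarefree and violates (iv). Passing to the complementary divisor if necessary, we find a divisor $\fe\neq\OO$ of norm at most $X^{2/3}$ with $\varphi_{b_0}(\fe)\in E'$, where $E'$ is the union of $E_{b_0}$ and one fixed translate of it. Let $\chi$ be a nontrivial character of $\{\pm1\}^{M_{b_0}}$. By the independence of the $a_{b_0,s}$, the composite $\chi\circ\varphi_{b_0}$ is a nontrivial ray class character, so $\sum_\fp\chi(\varphi_{b_0}(\fp))/\Nm\fp$ converges. For fixed $\xi,\xi'$, the function $h(\fp)$ is bounded, is monotone in $\Nm\fp$, and tends to zero pointwise. Partial summation gives
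\[
\prod_{\fp\notin\Sigma,\ \Nm\fp\leq X}\Big(1+\frac{\chi(\varphi_{b_0}(\fp))\,h(\fp)}{\Nm\fp}\Big)\longrightarrow1 .
\]
For the trivial character the product is $O_K(Z^4)$ by \eqref{mertens}. By orthogonality, the sum of $h(\fe)/\Nm\fe$ over the ideals $\fe\neq\OO$ in question is at most $O_K(Z^4/(Ck^5))+o(1)$. Insert this in \eqref{key}, use $\log X/\log R_{b_0}\leq k/\theta$, and sum over the $k+1$ choices of $b_0$. This proves (c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{sv}]
If $C$ is large, then so is $L$. By \cite[Proposition 4.3]{Ma} and smooth approximation, there is then a function $\Phi_0$, supported in $\sum t_l\leq1$, such that
\[
\sum_lI(\Phi|_{t_{x_l}=0})\geq\tfrac12(\log L)\,I(\Phi)>0 .
\]
(The function in \cite{Ma} is, up to sign, the mixed derivative of $\Phi_0$.) Put $\Phi^{(l)}=f(t_{x_l})\cdot\Phi|_{t_{x_l}=0}$. Lemma \ref{sums} applies to $\Phi^{(l)}$, and $I(\Phi^{(l)})=c_fI(\Phi|_{t_{x_l}=0})$. Moreover $\nu_\Phi(u)=\nu_{\Phi^{(l)}}(u)$ whenever $P_l$ is prime.

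Let $\mathcal U'$ be the set of $u\in\mathcal U$ satisfying (iii) and (iv). Apply Lemma \ref{sums}(b) to $\Phi$ and Lemma \ref{sums}(c) to each $\Phi^{(l)}$. This gives
\[
\sum_{u\in\mathcal U'}\nu_\Phi(u)\,\#\{l:P_l\text{ is prime}\}\geq\Big(\theta-\frac{C_1c_f}C+o(1)\Big)H\sum_lI(\Phi|_{t_{x_l}=0}).
\]
Take $C\geq\max(2C_1c_f/\theta,\,8/\theta)$. Since $\log L\geq Cm$, the right side is at least $(2m+o(1))I(\Phi)H$. By Lemma \ref{sums}(a), for a suitable $w$ and all large $N$, some $u\in\mathcal U'$ has at least $m$ of the $P_l$ prime.
\end{proof}

\section{Final Remark}
Theorem \ref{main} reduces Question \ref{qe}, in each genus, to the finite list of arithmetic surfaces of that genus. We have not computed these lists.

Jeon also realizes each pair by the ordinary trace field and quaternion algebra in genus two \cite[Theorem 1.3]{Je}. Our argument does not give an integral version of that statement, because the trace field in Lemma \ref{surface} contains $\sqrt{p+1}$ and $\sqrt{q+1}$. However, the reduced norm maps our genus two group onto a subgroup of $K^\times/K^{\times2}$ of order at most four, and the kernel lifts to the norm one group of $A$. So for $g\equiv1\pmod4$, every nonarithmetic pair is realized on $S_g$ with integral traces and with the ordinary invariants equal to $(K,A)$ as well. It would be interesting to know whether this is possible in genus two.

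\begin{thebibliography}{99}
\bibitem{Au} J.~Audibert, \emph{Zariski-dense Hitchin representations in uniform lattices}, Math. Ann. \textbf{392} (2025), 2933--2967.
\bibitem{BL} G.~Baldi, Y.~H.~J.~Lam, \emph{Murphy's law in non-abelian Hodge theory}, arXiv:2608.02875.
\bibitem{Bo} A.~Borel, \emph{Commensurability classes and volumes of hyperbolic $3$-manifolds}, Ann. Scuola Norm. Sup. Pisa \textbf{8} (1981), 1--33.
\bibitem{CHLPT} A.~Castillo, C.~Hall, R.~Lemke Oliver, P.~Pollack, L.~Thompson, \emph{Bounded gaps between primes in number fields and function fields}, Proc. Amer. Math. Soc. \textbf{143} (2015), 2841--2856.
\bibitem{CD} G.~Cosac, C.~D\'oria, \emph{Closed geodesics on semi-arithmetic Riemann surfaces}, arXiv:2004.13683.
\bibitem{Go} W.~Goldman, \emph{Trace coordinates on Fricke spaces of some simple hyperbolic surfaces}, in Handbook of Teichm\"uller theory II, Eur. Math. Soc., 2009, 611--684.
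\bibitem{HB} D.~R.~Heath-Brown, \emph{The divisor function at consecutive integers}, Mathematika \textbf{31} (1984), 141--149.
\bibitem{Hi} J.~Hinz, \emph{A generalization of Bombieri's prime number theorem to algebraic number fields}, Acta Arith. \textbf{51} (1988), 173--193.
\bibitem{Je} B.~Jeon, \emph{Realizing algebraic invariants of hyperbolic surfaces}, arXiv:1601.01357.
\bibitem{KM} J.~Kahn, V.~Markovic, \emph{Finding cocompact Fuchsian groups of given trace field and quaternion algebra}, lecture at the IAS, October 2015.
\bibitem{Ke} S.~Kerckhoff, \emph{The Nielsen realization problem}, Ann. of Math. \textbf{117} (1983), 235--265.
\bibitem{LY} Q.~Luo, C.~Yu, \emph{Genus two surface subgroups in uniform lattices of $\mathrm{PSL}_n(\R)$}, arXiv:2612.11594.
\bibitem{MR} C.~Maclachlan, A.~Reid, \emph{The arithmetic of hyperbolic $3$-manifolds}, Springer, New York, 2003.
\bibitem{Ma} J.~Maynard, \emph{Small gaps between primes}, Ann. of Math. \textbf{181} (2015), 383--413.
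\bibitem{MRu} B.~Mazur, K.~Rubin, \emph{Ranks of twists of elliptic curves and Hilbert's tenth problem}, Invent. Math. \textbf{181} (2010), 541--575.
\bibitem{Mi} T.~Mitsui, \emph{Generalized prime number theorem}, Jap. J. Math. \textbf{26} (1956), 1--42.
\bibitem{Ne} W.~Neumann, \emph{Realizing arithmetic invariants of hyperbolic $3$-manifolds}, Contemp. Math. \textbf{541} (2011), 233--246.
\bibitem{Po} D.~H.~J.~Polymath, \emph{Variants of the Selberg sieve, and bounded intervals containing many primes}, Res. Math. Sci. \textbf{1} (2014), Art. 12.
\bibitem{Ta} K.~Takeuchi, \emph{A characterization of arithmetic Fuchsian groups}, J. Math. Soc. Japan \textbf{27} (1975), 600--612.
\bibitem{TZ} T.~Tao, T.~Ziegler, \emph{Infinite partial sumsets in the primes}, J. Anal. Math. \textbf{151} (2023), 375--389.
\bibitem{Wo} S.~Wolpert, \emph{The Fenchel--Nielsen deformation}, Ann. of Math. \textbf{115} (1982), 501--528.
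\end{thebibliography}
\end{document}
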